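\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}

\numberwithin{equation}{section}
\newcommand{\car}{\curvearrowright}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}
\newcommand{\Ad}{\operatorname{Ad}}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
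\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Solid ergodicity for homogeneous actions]{Algebraicity of subequivalence relations and solid ergodicity for homogeneous actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a structure theorem for arbitrary measurable subequivalence relations of volume preserving algebraic actions. The non-amenable part of the algebraic hull is piecewise algebraic, and the ergodic components have positive measure along the orbits of countably many algebraic groups. As an application, let $\Lambda$ be any lattice in a simple Lie group $G$. Then $\Lambda\car G/\Lambda$ is solidly ergodic if and only if every subgroup of $\Lambda\times\Lambda$ that preserves a non-constant rational function on $G$ acts amenably. For arithmetic hyperbolic $n$-manifolds, this means that there is no proper finite volume totally geodesic submanifold of dimension at least $n/2+1$. We also obtain solidly ergodic actions of higher rank lattices on compact homogeneous spaces and on tori.
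\end{abstract}

\maketitle

\section{Introduction}

A countable p.m.p. equivalence relation has a huge supply of subequivalence relations, since any measurable subset of it generates one. It is therefore rare that one can describe the ergodic decompositions of all of them. I. Chifan and A. Ioana \cite{CI08} did this for Bernoulli actions by showing that their orbit equivalence relations are {\it solidly ergodic}, in the terminology of \cite{Ga10}: every subequivalence relation is the disjoint union of an amenable relation and of countably many ergodic ones. Their approach through Popa's deformation/rigidity theory was extended to Gaussian actions \cite{Bo12}, to type III relations \cite{Ma16} and, by D. Drimbe, to coinduced actions \cite{Dr20}.

Much less is known for actions on manifolds. N. Ozawa proved that $SL_2(\Z)\car\mathbb T^2$ is solidly ergodic \cite{Oz08}, and P. Jolissaint recently treated the other irreducible representations of $SL_2$ \cite{Jo26}. A related dichotomy for subequivalence relations was found by Ioana for $\mathbb T^2$ \cite{Io09}, and by Ioana and Y. Shalom for certain homogeneous spaces $G/\Lambda$ \cite{IS10}. These results depend on non-zero tangent or cotangent vectors having amenable stabilizers. For the adjoint representation of a non-compact simple Lie group, this is true only for the local types $SL_2(\R)$ and $SL_2(\mathbb C)$. We address the general question: what are the ergodic components of a subequivalence relation of a homogeneous action, and which of these actions are solidly ergodic?

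We work in the following setting.

\begin{definition}\label{def}
An {\it algebraic system} $(L,M,\Delta,X)$ consists of
\begin{itemize}
\item the group $L$ of real points of a linear algebraic group, acting algebraically on the set $M$ of real points of a smooth irreducible variety and preserving a smooth volume;
\item a countable subgroup $\Delta<L$ acting essentially freely on $M$;
\item a Borel set $X\subset M$ of finite positive volume.
\end{itemize}
Its {\it equivalence relation} is the restriction of $\cR_{\Delta\car M}$ to $X$.
\end{definition}

\begin{example}\label{example}
Taking a fundamental domain for $X$, we recover the orbit equivalence relations of the following actions.
\begin{enumerate}
\item[(i)] $\Gamma\car G/\Lambda$, where $G$ is a connected center-free simple Lie group, $\Gamma<G$ is countable and $\Lambda<G$ is a lattice. Here $\Delta=\Gamma\times\Lambda$ acts on $G$ by left and right translations.
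\item[(ii)] $\Gamma\car\mathbb T^n$, where $\Gamma<GL_n(\Z)$. Here $\Delta=\Z^n\rtimes\Gamma$ acts on $\R^n$.
\end{enumerate}
\end{example}

For a Lie group $H$, we denote by $H^+$ the subgroup generated by its connected simple Lie subgroups of non-compact type. If $H$ is linear, then $H^+$ is the identity component of an algebraic group. A subequivalence relation $\cS$ of an algebraic system has a natural cocycle into $\Delta$, and thus an {\it algebraic hull} $H_x<L$ at almost every point, in the sense of R. Zimmer (see Section \ref{hull}). A priori, $x\mapsto H_x$ is just a measurable map.

\begin{main}\label{A}
Let $\cS$ be any subequivalence relation of the equivalence relation of an algebraic system $(L,M,\Delta,X)$. Then there is a measurable map $x\mapsto P_x$, taking only countably many values, from $X$ to the connected subgroups $P=P^+$ of $L$, such that for almost every $x\in X$:
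\begin{enumerate}
\item $P_{\delta x}=\delta P_x\delta^{-1}$ whenever $\delta\in\Delta$ and $(\delta x,x)\in\cS$.
\item The set of $p\in P_x$ such that $px$ lies in the $\cS$-ergodic component of $x$ has positive Haar measure.
\item $H_x^+$ is a normal subgroup of the connected stabilizer of $x$ in $P_x$, and it normally generates $P_x$.
\end{enumerate}
If $\Delta$ is discrete in $L$, then $P_x$ is trivial exactly on the amenable ergodic components.
\end{main}

Theorem \ref{A} can be viewed as a counterpart for subequivalence relations of the algebraicity theorems of M. Ratner \cite{Ra91} and of Y. Benoist and J.-F. Quint \cite{BQ11}. Unlike those theorems, it only concerns the ergodic components of the volume. On the other hand, it makes no assumption on $\cS$, whose generators may be defined on arbitrary measurable sets. For the same reason, positive measure in (2) cannot be improved to full measure. By (3), the pair $(x,P_x)$ leaves only finitely many possibilities for $H_x^+$.

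There is an evident obstruction to solid ergodicity: a subgroup of $\Delta$ may act non-amenably and still preserve a non-constant rational function. Our second result shows that for a lattice acting on its own homogeneous space, and in two further cases, there is no other.

\begin{main}\label{B}
Let $G$ be a connected non-compact center-free simple Lie group, $\Gamma<G$ a discrete subgroup and $\Lambda<G$ a lattice. Assume that one of the following holds:
\begin{itemize}
\item $\Gamma$ is commensurable with $\Lambda$.
\item $\Gamma$ and $\Lambda$ are cocompact lattices.
\item $G$ has real rank one.
\end{itemize}
Then $\cR_{\Gamma\car G/\Lambda}$ is solidly ergodic if and only if every subgroup of $\Gamma\times\Lambda$ that preserves a non-constant rational function on $G$ acts amenably on $G$.
\end{main}

Both alternatives occur, already for different lattices in $SL_3(\R)$. For a lattice $\Gamma<SO(n,1)^\circ$, let $k(\Gamma)$ be the largest dimension of a proper totally geodesic subspace of $\mathbb H^n$ on which its stabilizer in $\Gamma$ acts with finite covolume. The proof of Theorem \ref{B} gives the following.

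\begin{mcor}\label{C}
Let $G$ be a connected non-compact center-free simple Lie group.
\begin{enumerate}
\item Let $\Lambda<G$ be a lattice all of whose non-amenable subgroups are Zariski dense. Then $\cR_{\Gamma\car G/\Lambda}$ is solidly ergodic for every discrete subgroup $\Gamma<G$.
\item For $n\ge3$, the action $PSL_n(\Z)\car PSL_n(\R)/PSL_n(\Z)$ is not solidly ergodic.
\item Let $\Gamma,\Lambda$ be arithmetic lattices in $G=SO(n,1)^\circ$. Then $\cR_{\Gamma\car G/\Lambda}$ is solidly ergodic if and only if $k(\Gamma)+k(\Lambda)\le n+1$.
\end{enumerate}
\end{mcor}

For tori, we can replace the condition on real stabilizers by one that only involves rational subgroups.

\begin{main}\label{D}
Let $\Gamma<GL_n(\Z)$ have Zariski closure $\mathbf G$. Let $\mathcal Q$ be the set of connected almost $\Q$-simple subgroups $\mathbf S<\mathbf G$ with $\mathbf S(\R)$ non-compact.
\begin{enumerate}
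\item If for every $\mathbf S\in\mathcal Q$ no non-compact simple factor of $\mathbf S(\R)^\circ$ fixes a non-zero vector of $\R^n$, then $\cR_{\Gamma\car\mathbb T^n}$ is solidly ergodic.
\item If $\Gamma$ has finite index in $\mathbf G(\Z)$ and some $\mathbf S\in\mathcal Q$ fixes a non-zero vector, then it is not.
\end{enumerate}
\end{main}

\begin{example}
Let $D$ be a central division algebra over $\Q$ of prime degree $p\ge3$. An arithmetic subgroup $\Lambda$ of $SL_1(D)$ is a cocompact lattice in $SL_p(\R)$, and the proper connected $\Q$-subgroups of $SL_1(D)$ are tori \cite[Lemma 3.1]{BGL22}. By Corollary \ref{C}, the action of $SL_p(\Z)$, or of any other discrete subgroup, on the compact manifold $SL_p(\R)/\Lambda$ is solidly ergodic. By Theorem \ref{D}, so is the action of $\Lambda$ on the torus associated to any rational representation of $SL_1(D)$ without fixed vectors. To our knowledge, no homogeneous action of a higher rank lattice was previously known to be solidly ergodic. Coinducing these actions gives further examples by \cite[Theorem A]{Dr20}.
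\end{example}

\begin{remark}
Theorem \ref{A} does not describe the ergodic components transversally to the orbits of $P_x$. Because of this, we do not prove Theorem \ref{B} for all pairs $\Gamma,\Lambda$ in higher rank. For arithmetic $\Gamma$, the two parts of Theorem \ref{D} are complementary when the groups in $\mathcal Q$ are almost simple over $\R$, but they leave $SL_2(\Z[\sqrt2])\car\mathbb T^4$ undecided.
\end{remark}

We briefly comment on the proof of Theorem \ref{A}. Stable manifolds are not available, because two nearby points need not admit the same long sequences of moves in $\cS$. We only use moves of bounded length, applied at scales that tend to zero. We first show that the hull is smooth in the sense of Lusin (Theorem \ref{regularity}). This combines a Calder\'on--Zygmund stopping time with a Liv\v sic type contraction. We then pass from smoothness to algebraicity by means of formal Killing fields, as in M. Gromov's theory of rigid geometric structures \cite{Gr88}, and of almost invariant measures on projective space, as in \cite{Io09,IS10}. (For the full $SL_2(\R)$-action on translation surfaces, algebraicity of the hull was proved by other means in \cite{EFW18}.) Finally, we prove a Mautner lemma for subequivalence relations (Theorem \ref{mautner}), in which the logarithm of a sub-Laplacian takes the place of the projective boundary used in \cite{Oz08}.

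{\bf Organization of the paper.} Section 2 collects preliminaries. Sections 3 and 4 contain the regularity theorem and the Mautner lemma. Theorem \ref{A} is proved in Section 5, and the results on solid ergodicity in Section 6.

\section{Preliminaries}

\subsection{Terminology}
Let $\cS$ be a subequivalence relation of the restriction of $\cR_{\Delta\car M}$ to $X$. We normalize the volume $\mu$ so that $\mu(X)=1$, and denote by $[\cS]$ the full group. The cocycle $c:\cS\to\Delta$ is defined by $c(y,x)x=y$. A map $\sigma$ from $X$ to a $\Delta$-space is {\it equivariant} if $\sigma(y)=c(y,x)\sigma(x)$ almost everywhere on $\cS$. We fix an invariant Borel map $\mathsf e:X\to[0,1]$ that generates the $\sigma$-algebra of invariant sets. Its fibers are the ergodic components, and we write $x\sim y$ if $x,y\in X$ and $\mathsf e(x)=\mathsf e(y)$. We denote by $\fl$ the Lie algebra of $L$ and by $\fl_x$ the isotropy algebra of $x\in M$.

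We use three standard facts about amenability.
\begin{enumerate}
\item[(A1)] If a cocycle from $\cS$ to a countable amenable group has amenable kernel, then $\cS$ is amenable.
\item[(A2)] If $\Delta$ is discrete and there is an equivariant map $X\to L/H$ with $H$ closed and amenable, then $\cS$ is amenable (see the proof of \cite[Theorem E]{IS10}).
\item[(A3)] If a lattice $\Delta'$ in a Lie group $L'$ acts amenably on a non-singular $L'$-space $Y$, then almost all stabilizers in $L'$ are amenable.
\end{enumerate}
For (A3), the induced action on $L'/\Delta'\times Y$ is amenable. Hence so is $L'\car Y$, since $L'/\Delta'$ has an invariant probability measure, and we can apply \cite{AEG94}.

\subsection{Lie algebras}
For a real Lie algebra $\fg$, let $\fg^+$ be the subalgebra generated by its non-compact simple subalgebras. It is a perfect ideal and $(\fg^+)^+=\fg^+$. A real algebraic group is amenable if and only if $\fg^+=0$. We write $E^\fh$ for the space of vectors in a module $E$ that are annihilated by $\fh$, and call them fixed.

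\begin{lemma}\label{lie}
Let $\fh=\fh^+$ be a subalgebra of a real Lie algebra $\fp$.
\begin{enumerate}
\item For any $\fh$-module $E$, the modules $E/E^\fh$ and $(\fh E)^*$ have no non-zero fixed vector.
\item If $\fh$ generates $\fp$ as an ideal, then $W=[\fh,\fp]$ satisfies $W+[W,W]=\fp$.
\item There are only finitely many ideals $\mathfrak i=\mathfrak i^+$ in $\fp$.
\end{enumerate}
\end{lemma}

{\it Proof.} Part (1) follows from $\fh=[\fh,\fh]$. For (2), let $\fs$ be a Levi subalgebra of $\fh$ and write $\fp=V\oplus\fp^\fs$, where $V=[\fs,\fp]\subset W$. The space $V+[V,V]$ is normalized by $\fp^\fs$ and contains $[V,\fp]$, so it is an ideal. It contains $\fs$, so the image of $\fh$ in the quotient is solvable and perfect, hence zero. For (3), let $\fs$ be a Levi subalgebra of $\fp$. Every simple subalgebra is conjugate into $\fs$, so $\mathfrak i$ is generated as an ideal by the ideal $\mathfrak i\cap\fs$ of $\fs$.
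\hfill$\blacksquare$

\subsection{Random walks and expanding bundles}
An {\it $\cS$-bundle} $V$ is a measurable field of finite dimensional Euclidean spaces $V_x$, together with a measurable cocycle of linear isomorphisms $V_x\to V_y$ for $(y,x)\in\cS$. We call $V$ {\it expanding} if almost no ergodic component carries an equivariant field of probability measures on the projective spaces $\mathbb P(V_x)$. This does not depend on the norms, and it passes to restrictions of $\cS$.

Given finitely many $\cS$-bundles, we can generate $\cS$ by countably many involutions in $[\cS]$ on each of which all these cocycles are bounded. Weighting them suitably, we get a symmetric probability measure on $[\cS]$ for which the cocycles and their inverses are log-integrable. Let $\omega=(S_1,S_2,\dots)\in\Omega$ be an i.i.d. sequence with this law, and put
$$T_n=S_n\cdots S_1,\qquad x_n=T_nx.$$
If $x$ has law $\mu$, then $(x_n)$ is a reversible Markov chain with the same ergodic components as $\cS$. Let $\chi(v)=\lim\frac1n\log|T_nv|$ be the Lyapunov exponent of $v\in V_x$. We denote by $V^<(x,\omega)$ and $V^\le(x,\omega)$ the subspaces on which $\chi<0$ and $\chi\le0$.

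\begin{lemma}\label{exponents}
For almost every $x$ the following hold.
\begin{enumerate}
\item Each non-zero $v\in V_x$ has $\chi(v)\ge0$ almost surely, and $\chi(v)>0$ almost surely if $V$ is expanding.
\item Each hyperplane of $V_x$ contains $V^\le(x,\omega)$ with probability zero. If $V^*$ is expanding, the same is true for $V^<(x,\omega)$.
\end{enumerate}
\end{lemma}

{\it Proof.} We work on an ergodic component. By Kifer's theorem \cite[Theorem III.1.2]{Ki86}, there is a filtration by invariant subbundles such that $\chi(v)$ is almost surely the top exponent of the smallest member $F$ containing $v$. By symmetry of the walk, the logarithm of the determinant on $F$ has mean zero, so the exponents of $F$ add up to zero. Hence $\chi(v)\ge0$, with equality only if all exponents of $F$ vanish. In that case every stationary field of probability measures on $\mathbb P(F)$ is equivariant, by Ledrappier's invariance principle \cite{Le86,AV10}. Stationary fields exist by compactness, so $V$ is not expanding. This proves (1). By Oseledets' theorem, the annihilators of $V^\le$ and $V^<$ are $(V^*)^<$ and $(V^*)^\le$. Thus (2) is (1) for $V^*$.
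\hfill$\blacksquare$

\subsection{The algebraic hull}\label{hull}
On each ergodic component, $c$ is cohomologous in $L$ to a cocycle into a smallest algebraic subgroup, which is unique up to conjugacy \cite[Section 9.2]{Zi84}. Conjugating back gives the equivariant field $x\mapsto H_x$. We put $\fh_x=\operatorname{Lie}(H_x)^+$. Algebraic actions on varieties and on probability measures on projective spaces are tame and have algebraic stabilizers \cite[Chapter 3]{Zi84}. Minimality of the hull therefore gives the following.
\begin{enumerate}
\item[(H1)] If $\sigma:X\to Z$ is an equivariant map to an algebraic $L$-space, then $H_x$ fixes $\sigma(x)$.
\item[(H2)] Let $V$ be the pull-back by such a map of an algebraic $L$-vector bundle. If $V_x^{\fh_x}=0$ almost everywhere, then $V$ is expanding.
\end{enumerate}
Indeed, an equivariant field of measures is $H_x$-invariant, and a probability measure on projective space that is invariant under a non-compact simple group is carried by its fixed points.

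The field $\fh_x$ is also measurable across ergodic components. To see this, take a walk for which $c$ is log-integrable and a rational representation $E$ of $L$. Vectors outside $E^{\fh_x}$ have positive exponent, by (H2) and Lemmas \ref{lie}(1) and \ref{exponents}. On $E^{\fh_x}$ the hull acts through an amenable group, which virtually preserves a flag with conformal quotients, so all exponents vanish by symmetry. Thus $E^{\fh_x}$ is the space of vectors with $\chi\le0$ almost surely, and this is measurable in $x$. Now let $E_1\subset E_2\subset\cdots$ exhaust the regular representation $\R[L]$. Since $\fh_x$ is perfect, Chevalley's theorem gives
\begin{equation}\label{chevalley}
\fh_x=\{a\in\fl\mid aE_j^{\fh_x}=0\}\quad\text{for all large }j.
\end{equation}

\section{Regularity of equivariant maps}

A measurable map $\sigma$ from $X$ to a manifold is {\it Lusin smooth} if for every $k$ almost all of $X$ is covered by countably many compact sets, on each of which $\sigma$ agrees with a $C^k$ map defined nearby. Such a map has well-defined jets of all orders almost everywhere.

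\begin{theorem}\label{regularity}
Let a countable group $\Delta$ act smoothly on manifolds $M$ and $Z$, the action on $M$ being essentially free and volume preserving. Let $\cS$ be a subequivalence relation of $\cR_{\Delta\car M}$ on a set $X$ of finite volume, and let $\sigma:X\to Z$ be equivariant. If $\sigma^*TZ$ is expanding, then $\sigma$ is Lusin smooth.
\end{theorem}

\subsection{Three elementary lemmas}
We write $\psi_s(y)=s^{-d}\psi(y/s)$ and $\nabla_hg(y)=g(y+h)-g(y)$.

\begin{lemma}\label{scales}
Let $\psi\in L^1(\R^d)$ have integral zero, and let $(G_j)_{j\in\Z}$ be an increasing family of sets of measure at most $1$. Then for every $\epsilon>0$,
$$\sum_j\big|\{|1_{G_j}*\psi_{2^j}|>\epsilon\}\big|\le C(\psi,\epsilon).$$
\end{lemma}

{\it Proof.} By $L^1$-approximation we may assume that $\hat\psi$ has compact support not containing $0$. Let $e_j(G)=\langle\gamma_{2^j}*1_G,1_G\rangle\in[0,1]$, where $\gamma$ is the Gaussian density. By Plancherel's theorem, $\|1_G*\psi_{2^j}\|_2^2\le C(e_j(G)-e_{j+1}(G))$. Since $|e_j(G)-e_j(G')|\le2|G\triangle G'|$, we have $\sum_j(e_j(G_j)-e_{j+1}(G_j))\le3$. Now apply Chebyshev's inequality.
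\hfill$\blacksquare$

\begin{lemma}\label{times}
Let $f:X\to\R$ be measurable, $\theta>0$ and $N\ge1/\theta$. The set of $(x,\omega)$ such that $f(x_n)\le f(x)$ for at most $\theta N$ values $1\le n\le N$ has measure at most $\sqrt{3\theta}$.
\end{lemma}

{\it Proof.} Extend the chain to negative times. Call $i$ low if $f(x_j)\le f(x_i)$ for at most $2\theta N$ values of $j$ with $0<|j-i|\le N$. Among $N$ consecutive times at most $2\theta N+1$ are low, as we see by considering the low time at which $f$ is largest. So $0$ is low with probability at most $3\theta$. Given $x_0$, the past and the future are independent and identically distributed. Hence the square of the measure in question is at most $3\theta$.
\hfill$\blacksquare$

The next proof is the self-correction argument used in polynomial testing \cite{RS96}.

\begin{lemma}\label{polynomial}
Let $g_i:\R^d\to\R$ be measurable, and assume that $\nabla_h^Kg_i(y)\to0$ locally in measure in $(y,h)$. Then for every ball there are polynomials $q_i$ of degree less than $K$ such that $g_i-q_i\to0$ in measure on that ball.
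\end{lemma}

{\it Proof.} We drop the index $i$, and write $\approx$ when a difference tends to $0$ in probability, uniformly for $y,u$ in bounded sets. Put $c_j=(-1)^{j+1}\binom Kj$ and $S(y,h)=\sum_{j=1}^Kc_jg(y+jh)$, so that $g(y)-S(y,h)=\pm\nabla^K_hg(y)$. Let $h,h'$ be independent, with fixed bounded compactly supported densities. For $j\ge1$ the pair $(y+jh,h')$ has a bounded density, and likewise with $h,h'$ exchanged. Hence
$$S(y,h)\approx\sum_{j,l=1}^Kc_jc_l\,g(y+jh+lh')\approx S(y,h').$$
Let $\tilde g(y)$ be the smallest median of $S(y,h)$, for $h$ uniform in the unit ball. Then $\tilde g$ is locally bounded, and $\tilde g(y)\approx S(y,h')$ for every $h'$ as above. In particular, $g-\tilde g\to0$ locally in measure. Moreover,
$$\nabla_u^K\tilde g(y)\approx\sum_{l=0}^K(-1)^{K-l}\tbinom KlS(y+lu,h+lh')=\sum_{j=1}^Kc_j\nabla^K_{u+jh'}g(y+jh)\approx0.$$
Thus $\nabla^K_u\tilde g(y)\to0$ locally uniformly. By Whitney's inequality \cite{DL04}, the $L^1$-distance on a ball from $\tilde g$ to the polynomials of degree less than $K$ is at most a constant times its $K$-th modulus of smoothness, so it tends to $0$.
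\hfill$\blacksquare$

\subsection{The stopping scale}
We assume the setting of Theorem \ref{regularity}. Cut $X$ into countably many sets, each lying in a volume preserving chart and mapped by $\sigma$ into a chart, and place their images apart from each other. We may then assume that $X\subset\R^d$, that $\mu$ is Lebesgue measure, and that $\sigma$ takes values in the open unit ball of $\R^m$. We put $\sigma=0$ outside $X$. For $T\in[\cS]$, the set $X$ is a countable union of {\it pieces} on which
$$T=\delta\quad\text{and}\quad\sigma\circ T=\Phi\circ\sigma,$$
where $\delta$ and $\Phi$ are smooth maps of $\R^d$ and $\R^m$ with bounded derivatives of all orders. We denote the derivative cocycles by $A_T(x)=D\delta(x)$ and $B_T(x)=D\Phi(\sigma(x))$. We choose a walk adapted to both and write $A_n,B_n$ when $T=T_n$. Let
$$W(x,\omega)=(TM)^\le(x,\omega),\qquad U(x,\omega)=(\sigma^*T^*Z)^<(x,\omega).$$
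By Lemma \ref{exponents}, each of these lies in any given hyperplane with probability zero.

Fix $k\ge1$ and put $\beta=k+\frac12$. For $\lambda\ge1$, call a closed ball $B$ of radius $r$ {\it flat} if there is a polynomial $Q_B$ of degree at most $k$ such that $|\sigma-Q_B|<\lambda r^\beta$ on a subset of $B$ of relative measure greater than $1-2^{-d-2}$. We choose $Q_B$ measurably, with rational coefficients. All balls of radius at least $\ell:=\lambda^{-1/\beta}$ are flat. Define
$$\tau(x)=\sup\big(\{0\}\cup\{2r-|x-z|\;:\;B(z,r)\text{ is not flat}\}\big).$$
Then $\tau$ is $1$-Lipschitz, it decreases with $\lambda$, we have $\tau\le2\ell$, and $B(x,s)$ is flat for all positive $s\ge\tau(x)$.

Below, $C$ denotes constants depending only on $d,m,k$. By the Remez inequality, the supremum of a polynomial of bounded degree on a ball is controlled by its supremum on any subset of definite relative measure. So if $B'\subset B$ are flat, with radii in $[r/2,r]$, then $|Q_B-Q_{B'}|\le C\lambda r^\beta$ on $B$. Since $\beta>k$, these estimates can be summed over dyadic scales. Put $Q_x=Q_{B(x,\tau(x))}$ if $\tau(x)>0$, and $Q_x=\lim_{s\to0}Q_{B(x,s)}$ otherwise. We obtain
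\begin{align}
&|\sigma-Q_x|\le C\lambda s^\beta\text{ on at least $7/8$ of }B(x,s),&&\text{if }s\ge\tau(x),\label{w1}\\
&|Q_x-Q_y|\le C\lambda s^\beta\text{ on }B(x,s),&&\text{if }s\ge\tau(x)+|x-y|,\label{w2}\\
&|D^jQ_x|\le C\ell^{-j}\text{ on }B(x,2\ell),&&\text{for all }j\ge0.\label{w3}
\end{align}
By \eqref{w3}, a composition of $Q_x$ with fixed smooth maps has derivatives of order $k+1$ of size $O(\ell^{-k-1})$. At a scale $s=o(\ell)$, it therefore differs from its Taylor polynomial of degree $k$ by
\begin{equation}\label{taylor}
O\big((s/\ell)^{k+1}\big)=o(\lambda s^\beta).
\end{equation}

Put $v(x)=\sigma(x)-Q_x(x)$, and let $x$ be a point of approximate continuity of $\sigma$. As $\lambda\to\infty$, the non-flat balls $B(z,r)$ with $|x-z|<2r$ have $r=o(\ell)$, because $\lambda r^\beta=(r/\ell)^\beta$. Hence $\tau(x)=o(\ell)$. By \eqref{w1}, we also have $v(x)\to0$, and $v(x)=0$ if $\tau(x)=0$.

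The estimate \eqref{w1} allows a fixed proportion of exceptional points. The next lemma removes them.

\begin{lemma}\label{outliers}
We have $\displaystyle\lim_{C_1\to\infty}\limsup_{\lambda\to\infty}\mu\big(\{x\in X\;:\;|v(x)|>C_1\lambda\tau(x)^\beta\}\big)=0$.
\end{lemma}

{\it Proof.} Let $T\in[\cS]$ and $t=\max(\tau(x),\tau(Tx))$. We first show that
\begin{equation}\label{almost}
v(Tx)=(B_T(x)+o(1))v(x)+O(\lambda t^\beta)\quad\text{as }\lambda\to\infty,
\end{equation}
where $o$ and $O$ are understood in probability over $x\in X$. We may assume $t>0$. The sets
$$G_s=\{y\in X\;:\;\tau(y)\le2s,\ |v(y)|\le C_0\lambda s^\beta\}$$
increase with $s$. For a suitable $C_0$, \eqref{w1} and \eqref{w2} show that $G_s$ has relative measure at least $7/8-o(1)$ in $B(x,s)$ when $\tau(x)\le s\le\ell$.

Consider the ellipsoid $\mathcal E_s=x+A_T(x)^{-1}B(0,s)$. Partition $X$ into countably many sets, on each of which the normalized indicator function of $A_T(x)^{-1}B(0,1)$ is within $1/8$ of a fixed such function in $L^1$. Lemma \ref{scales} then shows that the relative measures of $G_s$ in $B(x,s)$ and in $\mathcal E_s$ differ by more than $1/4$ for only $O(1)$ dyadic values of $s$. So there is $s\ge t$ with $s=O(t)$ such that $G_s$ fills at least half of $\mathcal E_s$.

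We may assume that $x$ is a density point of its piece. Using \eqref{w2} at $x$ and \eqref{w1} at $Tx$, we see that at least a quarter of the points $y\in\mathcal E_s$ satisfy
$$Q_{Tx}(\delta y)=\sigma(Ty)+O(\lambda s^\beta)=\Phi(Q_x(y))+O(\lambda s^\beta).$$
By \eqref{taylor} and the Remez inequality, $Q_{Tx}(Tx)=\Phi(Q_x(x))+O(\lambda t^\beta)$. Since $\sigma(Tx)=\Phi(\sigma(x))$ and $v(x)\to0$, this gives \eqref{almost}.

Next, let $u_n\to u$ be unit vectors in $\R^m$. Almost surely some $\eta\in U(x,\omega)$ has $\eta(u)\ne0$, and $|\eta(u_n)|\le|\eta B_n^{-1}|\,|B_nu_n|$ shows that $|B_nu_n|\to\infty$. By compactness of the sphere,
\begin{equation}\label{uniform}
\int_X\sup_{|u|=1}\Pr\big(|B_n(x)u|\le2\big)\,d\mu(x)\longrightarrow0.
\end{equation}

If the lemma fails, there are $\kappa>0$ and $\lambda_i\to\infty$ such that $O_i=\{x\in X:|v(x)|>i\lambda_i\tau(x)^\beta\}$ has measure at least $\kappa$. Fix an even $n$ for which the integral in \eqref{uniform} is less than $\kappa^2/2$. By reversibility, $x$ and $x_n$ both lie in $O_i$ with probability at least $\kappa^2$, and the pair $(x,x_n)$ is exchangeable. So with probability at least $\kappa^2/2$ both lie in $O_i$ and $|v(x_n)|\le|v(x)|$. On this event $\lambda_it^\beta<|v(x)|/i$. By \eqref{almost}, we then have $|B_nv(x)|\le2|v(x)|$ outside an event of probability tending to $0$. Since $v(x)$ does not depend on $\omega$, this contradicts the choice of $n$.
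\hfill$\blacksquare$

\subsection{Proof of Theorem \ref{regularity}}
By \eqref{w2} and Whitney's extension theorem, $\sigma$ agrees almost everywhere on the closed set $\{\tau=0\}$ with a $C^k$ map. It is therefore enough to show that the set $X_0$ of $x\in X$ with $\tau(x)>0$ for all $\lambda$ is null. Assume the contrary.

For $x\in X_0$, there is a non-flat ball $B(z,\rho)$ with $2\rho-|x-z|>\tau(x)/2$. Choose measurably a dyadic number $r=r(x)$ such that there is such a ball with $r/2<\rho\le r$. Then $B(z,\rho)\subset B(x,3r)$, $\tau(x)\le4r$, and $r=o(\ell)$ almost everywhere. Define
$$g_x(y)=\frac{(\sigma-Q_x)(x+ry)}{\lambda r^\beta}.$$

{\bf Claim.} Let $w\in W(x,\omega)$ and $\eta\in U(x,\omega)$ depend measurably on $(x,\omega)$. Then $\eta(\nabla_w^{k+1}g_x(y))\to0$ in probability as $\lambda\to\infty$, where $(x,\omega)\in X_0\times\Omega$ and $y$ is uniform in any fixed ball.

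{\it Proof of the Claim.} Put $y_j=x+r(y+jw)$ for $0\le j\le k+1$. With probability tending to $1$, these points lie in $X$. Call $n$ {\it good} if
$$\tau(T_ny_0)\le\tau(y_0)\quad\text{and}\quad|v(T_ny_j)|\le C_1\lambda\tau(T_ny_j)^\beta\ \text{ for all }j.$$
Given $\epsilon>0$, we first find $C_1$ with the following property: for every $n_0$ there is $N$ such that, for large $\lambda$, some $n\in[n_0,N]$ is good with probability at least $1-\epsilon$.

Let $\mathcal B$ be the set of $(z,\omega)\in X\times\Omega$ for which $\tau(T_nz)\le\tau(z)$ for at most $\theta N$ values $n\le N$, or $|v(T_nz)|>C_1\lambda\tau(T_nz)^\beta$ for more than $\theta N/(2k+4)$ values $n\le N$. For $N\ge1/\theta$, Lemma \ref{times} and Markov's inequality bound its measure by
$$\sqrt{3\theta}+\tfrac{2k+4}{\theta}\,\mu\big(X\cap\{|v|>C_1\lambda\tau^\beta\}\big).$$
By Lemma \ref{outliers}, we can make this as small as we wish for large $\lambda$, by choosing first $\theta$ and then $C_1$. Given $(x,\omega)$ with $|w|\le R$, the probability that $(y_j,\omega)\in\mathcal B$ is at most a constant, depending on $R$ and the ball, times the Hardy--Littlewood maximal function of $1_{\mathcal B}(\cdot,\omega)$ at $x$. By the maximal inequality, we can thus arrange that no $(y_j,\omega)$ lies in $\mathcal B$ with probability at least $1-\epsilon$. Then at least $\theta N/2$ values $n\le N$ are good, and we take $N>2n_0/\theta$.

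Now fix $n$, denote images under $T_n$ by primes, and let $\lambda\to\infty$. With probability tending to $1$, all $y_j$ lie in the piece of $T_n$ containing $x$, and all $y_j'$ lie in the piece of $T_n^{-1}$ containing $x'$. Also $\sigma(y_j')\to\sigma(x')$ in probability. So $y_j'=\delta y_j$ and $\sigma(y_j)=\Psi(\sigma(y_j'))$, where $D\Psi(\sigma(x'))=B_n^{-1}$. If $n$ is good, then
$$\tau(y_0')+|y_j'-y_0'|\le s:=C(1+|y|+|A_nw|)\,r.$$
By \eqref{w2}, the polynomial $Q=Q_{y_0'}$ satisfies $|\sigma(y_j')-Q(y_j')|\le(C_1+C)\lambda s^\beta$, and this tends to $0$. Therefore
$$\sigma(y_j)=(\Psi\circ Q\circ\delta)(y_j)+(B_n^{-1}+o(1))\big(\sigma(y_j')-Q(y_j')\big).$$
Take the difference of order $k+1$ in $j$. By \eqref{taylor}, the first term contributes $o(\lambda r^\beta)$. Since $\nabla^{k+1}$ annihilates $Q_x$, we get
$$|\eta(\nabla_w^{k+1}g_x(y))|\le C(C_1+C)\,|\eta B_n^{-1}|\,(1+|y|+|A_nw|)^\beta+o(1).$$
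Almost surely $|\eta B_n^{-1}|$ decays exponentially while $|A_nw|$ grows subexponentially. Since $C_1$ does not depend on $n_0$, the claim follows by taking $n_0$ large.
\hfill$\square$

Take independent paths $\omega_{ij}$ for $1\le i\le m$ and $1\le j\le d$. Almost surely, for each $i$ the spaces $W(x,\omega_{ij})$ span $\R^d$, and for each function $i\mapsto j(i)$ the spaces $U(x,\omega_{i,j(i)})$ span $(\R^m)^*$. Given $h\in\R^d$, write $h=\sum_jw_{ij}$ with $w_{ij}\in W(x,\omega_{ij})$, for each $i$. In the commutative ring generated by translations, $\nabla_h$ lies in the ideal generated by $\nabla_{w_{i1}},\dots,\nabla_{w_{id}}$. Hence, for $K=m(dk+1)$, the operator $\nabla_h^K$ lies in the ideal generated by the products $\prod_{i=1}^m\nabla^{k+1}_{w_{i,j(i)}}$. For each such product, every coordinate functional is a sum $\sum_i\eta_i$ with $\eta_i\in U(x,\omega_{i,j(i)})$. None of these choices depends on $\lambda$. So the Claim shows that $\nabla_h^Kg_x(y)\to0$ locally in measure in $(x,y,h)$.

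We can now fix $x\in X_0$ and a sequence $\lambda\to\infty$ along which Lemma \ref{polynomial} applies to $g_x$. For $R\ge4$, we get polynomials $q$ of degree less than $K$ with $g_x-q\to0$ in measure on $B(0,R)$. By \eqref{w1} and the Remez inequality, eventually $|q|\le CR^\beta$ on $B(0,R)$. Hence, on $B(0,3)$, the polynomial $q$ is within $CR^{\beta-k-1}=CR^{-1/2}$ of its Taylor polynomial of degree $k$. If $R$ and then $\lambda$ are large, this shows that $B(z,\rho)$ is flat, a contradiction.
\hfill$\blacksquare$

\section{A Mautner lemma for subequivalence relations}

\begin{theorem}\label{mautner}
Let $N\car(Y,\mu)$ be a measure preserving Borel action of a Lie group on a standard $\sigma$-finite space. Let $P\lhd N$ be closed, connected and unimodular, and let $y\mapsto W_y\subset\fp$ be an $N$-equivariant Borel field of subspaces. Let $\Delta<N$ be a countable subgroup acting essentially freely, and let $\cS$ be a subequivalence relation of $\cR_{\Delta\car Y}$ on a set $X$ of finite measure. Assume that $W_x+[W_x,W_x]=\fp$ for $x\in X$ and that the $\cS$-bundle $W^*$ is expanding.

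Then $\{p\in P\mid px\sim x\}$ has positive Haar measure for almost every $x\in X$.
\end{theorem}

\subsection{Sub-Laplacians}
We may assume that $P$ is non-trivial. Fix for now a subspace $W\subset\fp$ with $W+[W,W]=\fp$. For $w\in\fp$, let $\partial_w$ be the left invariant vector field, viewed as a skew-adjoint operator on $L^2(P)$. A Euclidean norm on $W$ with orthonormal basis $(w_i)$ defines
$$\cL=1+\sum_i\partial_{w_i}^*\partial_{w_i}.$$
If two norms have ratio between $e^{-b}$ and $e^b$, then $\|\log\cL'-\log\cL\|\le2b$, because the logarithm is operator monotone.

For $f\in C_c(P)$, the operator $\cL^{-1/2}f$ is compact by H\"ormander's subelliptic estimate \cite{Ho67}. If $f$ is also smooth, then
$$[\log\cL,f]=\int_0^\infty(t+\cL)^{-1}[\cL,f](t+\cL)^{-1}dt.$$
Here $[\cL,f]$ has order one in the $\partial_{w_i}$ and compactly supported coefficients, so the integrand is compact and has norm $O((1+t)^{-3/2})$. Hence
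\begin{equation}\label{compact}
[\log\cL'-\log\cL,f]\ \text{ is compact for all }f\in C_c(P).
\end{equation}

In the next two lemmas, $w$ is a random unit vector of $W$ that lies in any given hyperplane with probability zero.

\begin{lemma}\label{onescale}
Let $M_t=\E\,t(t+\partial_w^*\partial_w)^{-1}$ and $\Pi=1_{(ut,\infty)}(\cL)$. Then $\|\Pi M_t\Pi\|\to0$ as $\min(t,u)\to\infty$.
\end{lemma}

{\it Proof.} Put $r=t^{-1/2}$, and let $\varrho$ be the right regular representation. Then $M_t=\varrho(m_r)$, where $m_r$ is the law of $\exp(rsw)$ and $s$ is an independent variable with density $\frac12e^{-|s|}$. Write $\fp=W\oplus Z$ and use the coordinates $(a,z)\mapsto\exp(ra+r^2z)$ near the identity. By the Campbell--Hausdorff formula, the group law in these coordinates converges smoothly on compact sets, as $r\to0$, to
$$(a,z)(a',z')=\big(a+a',\,z+z'+\tfrac12[a,a']_Z\big).$$
This defines a nilpotent group $P_0$, which is generated by $\exp W$.

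Let $w_1,\dots,w_J$ be independent copies of $w$, where $J=\dim\fp$. Let $V_j$ be the Zariski closure of $\exp(\R w_1)\cdots\exp(\R w_j)$ in $P_0$, which is irreducible. If $V_j\ne P_0$, then the $a\in W$ with $V_j\exp(\R a)=V_j$ form a proper subspace, so $\dim V_{j+1}>\dim V_j$ almost surely. Thus, almost surely, the polynomial map $(s_j)\mapsto\prod_j\exp(s_jw_j)\in P_0$ is a submersion off a null set. By the implicit function theorem, $m_r^{*J}$ converges in our coordinates, in total variation, to an absolutely continuous measure.

Given $\kappa>0$, it follows that for small $r$ the measure $m_r^{*J}$ is within $\kappa$ of a measure $g_r$ that has a fixed smooth compactly supported density in our coordinates. Differentiating this density gives $\|\cL^{1/2}\varrho(g_r)\|\le C_\kappa/r$. Hence $\|\Pi M_t^J\|\le\kappa+C_\kappa u^{-1/2}$. Since $M_t\ge0$, Jensen's inequality gives $\|\Pi M_t\Pi\|^J\le\|\Pi M_t^J\Pi\|$.
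\hfill$\blacksquare$

\begin{lemma}\label{drift}
Let $0<a<b$. Let $|\cdot|_n$ be random Euclidean norms on $W$, with operators $\cL_n$, and let $\Omega_n$ be events of probability tending to $1$ on which
$$e^{-bn}|\cdot|\le|\cdot|_n\le e^{bn}|\cdot|\quad\text{and}\quad|w|_n\le e^{-an}.$$
Then for every large $n$ there is $C_n$ such that
$$\E\big[\log\cL_n-\log\cL\mid\Omega_n\big]\ge\frac{an}3-C_n\cL^{-1/2}.$$
\end{lemma}

{\it Proof.} Put $K_t=\E[t(t+\cL_n)^{-1}\mid\Omega_n]$. On $\Omega_n$ we have $\cL_n\ge e^{-2bn}\cL$ and $\cL_n\ge e^{2an}\partial_w^*\partial_w$. So for large $n$,
$$K_t\le1,\qquad K_t\le te^{2bn}\cL^{-1},\qquad K_t\le2M_{te^{-2an}}.$$
Let $\Pi_1,\Pi_2,\Pi_3$ be the spectral projections of $\cL$ for the intervals $[1,te^{-an}]$, $(te^{-an},te^{2bn}]$ and $(te^{2bn},\infty)$. By positivity, $K_t\le3\sum_i\Pi_iK_t\Pi_i$. By Lemma \ref{onescale}, there are $\kappa_n\to0$ such that
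$$K_t\le3\big(\Pi_1+\kappa_n\Pi_2+te^{2bn}\cL^{-1}\Pi_3\big)\quad\text{for all }t\ge e^{3an}.$$
For smaller $t$ we use $K_t\le te^{2bn}\cL^{-1}$. Put $s=3/(an)$ and recall that $z^{-s}=\frac{\sin\pi s}\pi\int_0^\infty\frac t{t+z}t^{-s-1}dt$. Integrating, we get for large $n$ and some $C_n'$,
$$\E[\cL_n^{-s}\mid\Omega_n]\le3\Big(e^{-3}+\big(\kappa_n+\tfrac s{1-s}\big)e^{6b/a}\Big)\cL^{-s}+C_n'\cL^{-1}\le\tfrac13\cL^{-s}+C_n'\cL^{-1}.$$
The logarithm is operator concave and operator monotone, so
$$\E\big[\log\cL_n-\log\cL\mid\Omega_n\big]\ge-\tfrac1s\log\big(\tfrac13+C_n'\cL^{s-1}\big).$$
Since $\log3>1$ and $s\le1/2$, the lemma follows.
\hfill$\blacksquare$

\subsection{Proof of Theorem \ref{mautner}}
Let $X_0$ be the set of $x\in X$ for which the conclusion fails. We first check that it is $\cS$-invariant. Let $F\subset X$ and $\delta\in\Delta$ satisfy $(\delta x,x)\in\cS$ for all $x\in F$. Each $P$-orbit meets only countably many ergodic components in Haar non-null sets, and a set that meets every orbit in a Haar null set is null. So for almost every $x\in F\setminus X_0$, the set $\{p\mid px\in F,\ px\sim x\}$ is non-null. Conjugating it by $\delta$ shows that $\delta x\notin X_0$.

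Assume that $X_0$ is not null, and fix a Euclidean norm on $\fp$. After shrinking $X_0$ to an invariant subset, we may assume that the exponents of $W$ lie in $(-b,b)$ and that the negative ones are less than $-a$, for some $0<a<b$. We replace $X$ by $X_0$ and normalize its measure.

Let $(\mathbf e_j)$ be an orthonormal basis of $\ell^2$. Define $u_i:Y\to\ell^2$ by $u_i(x)=\mathbf e_{\lfloor2^i\mathsf e(x)\rfloor}$ on $X$ and $u_i=0$ elsewhere, and put $u_i^x(p)=u_i(px)$. By our assumption, $\langle u_i^x(p),u_i^x(p')\rangle\to0$ for almost every $(p,p')$. Testing against operators of rank one, we get
\begin{equation}\label{weak}
\|K(\phi u_i^x)\|\to0\quad\text{for all }\phi\in C_c(P)\text{ and all compact operators }K\text{ on }L^2(P).
\end{equation}

For $y\in Y$ and $\delta\in N$, let $\cL_{y,\delta}$ be the operator associated to $W_y$ and the norm $|\Ad(\delta)\,\cdot\,|$. Put $D_{y,\delta}=\log\cL_{y,\delta}-\log\cL_{y,e}$. For fixed $\delta$, these operators are bounded uniformly in $y$. Fix a free ultrafilter $\mathcal U$. For $(F,\delta)$ as above and $\phi,\psi\in C_c(P)$, define
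$$I_{F,\delta}(\phi,\psi)=\lim_{i\to\mathcal U}\int_F\langle D_{x,\delta}(\phi u_i^x),\psi u_i^x\rangle\,d\mu(x).$$
This is bounded by $\|\phi\|_2\|\psi\|_2\int_F\|D_{x,\delta}\|d\mu$. By \eqref{compact} and \eqref{weak}, it only depends on $\phi\bar\psi$. Hence $I_{F,\delta}(\phi,\psi)=\int_P\phi\bar\psi\,G_{F,\delta}$ for a function $G_{F,\delta}$ bounded by $\int_F\|D_{x,\delta}\|d\mu$.

{\bf Claim.} The function $G_{F,\delta}$ has a continuous version, and $G_{\delta F,\delta^{-1}}(e)=-G_{F,\delta}(e)$.

{\it Proof of the Claim.} For $h\in P$, put $\phi_h(p)=\phi(ph^{-1})$. The unitary $\varrho(h)$ sends $\phi_hu_i^x$ to $\phi u_i^{hx}$ and conjugates $\partial_w$ to $\partial_{\Ad(h)w}$. Since $\Ad(h)W_x=W_{hx}$, it conjugates $D_{x,\delta}$ to an operator within $o(1)$ of $D_{hx,\delta}$ as $h\to e$, uniformly in $x$. Also $\mu(hF\triangle F)\to0$. Hence
$$|I_{F,\delta}(\phi_h,\phi_h)-I_{F,\delta}(\phi,\phi)|\le o(1)\|\phi\|_2^2$$
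uniformly in $\phi$. So $G_{F,\delta}$ agrees almost everywhere with a uniformly continuous function.

Let $\Theta$ be the unitary multiple of $f\mapsto f(\delta\,\cdot\,\delta^{-1})$. It conjugates $D_{\delta x,\delta^{-1}}$ to $-D_{x,\delta}$. It sends $\phi u_i^{\delta x}$ to $p\mapsto(\Theta\phi)(p)\,u_i(\delta px)$, and $u_i(\delta px)=u_i^x(p)$ whenever $px\in F$. Therefore
$$I_{\delta F,\delta^{-1}}(\phi,\phi)+I_{F,\delta}(\Theta\phi,\Theta\phi)\to0$$
when $\|\phi\|_2=1$ and the support of $\phi$ shrinks to $e$.
\hfill$\square$

Write $D_n(x,\omega)=D_{x,c(x_n,x)}$. For each value $T$ of $T_n$, let $G_T=\sum_\delta G_{F_\delta,\delta}$, where $F_\delta=\{x\mid Tx=\delta x\}$. These sums and their expectation converge uniformly, by log-integrability. By the Claim, $G_{T^{-1}}(e)=-G_T(e)$. Since the walk is symmetric,
\begin{equation}\label{zero}
\E\,G_{T_n}(e)=0\quad\text{for all }n.
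\end{equation}

On the other hand, let $w$ be a uniformly distributed unit vector in $W^<(x,\omega)$. By Lemma \ref{exponents}(2) and Oseledets' theorem, Lemma \ref{drift} applies for almost every $x$ to the norms $|\Ad(c(x_n,x))\,\cdot\,|$. Let $X_n$ be the set of $x$ for which its conclusion holds at time $n$ and $\Pr(\Omega_n)\ge1/2$. Then $\mu(X_n)\to1$. The functions $\|D_n\|/n$ are bounded by Birkhoff averages of an integrable function, so they are uniformly integrable. Thus the pairs $(x,\omega)$ with $x\notin X_n$ or $\omega\notin\Omega_n$ contribute $o(n)$. The error term in Lemma \ref{drift} disappears as $i\to\infty$, by \eqref{weak}. For $\|\phi\|_2=1$, Fatou's lemma gives
$$\int_P|\phi|^2\,\E\,G_{T_n}\ge\frac{an}6\int_P|\phi(p)|^2\mu(X_n\cap p^{-1}X)\,dp-o(n),$$
where $o(n)$ does not depend on $\phi$. Shrinking the support of $\phi$, we get $\E\,G_{T_n}(e)\ge an/6-o(n)$. This contradicts \eqref{zero}.
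\hfill$\blacksquare$

\section{Proof of Theorem \ref{A}}

Consider the measurable fields of subspaces of $\fl$ that take countably many values and contain $\fh_x$ almost everywhere. This class is closed under countable intersections. Minimizing the integral of the dimension, we find a smallest member $x\mapsto\fp_x$. It is equivariant, since $\Delta$ is countable. By (H1), the normalizer of $\fp_x$ contains $\fh_x$, hence also $\fp_x$ by minimality. So $\fp_x$ is a subalgebra. Minimality also gives $\fp_x=\fp_x^+$. The ideal $\mathfrak i$ generated by $\fh_x$ in $\fp_x$ satisfies $\mathfrak i=\mathfrak i^+$, so it takes countably many values by Lemma \ref{lie}(3). Thus
\begin{equation}\label{generates}
\fh_x\text{ generates }\fp_x\text{ as an ideal.}
\end{equation}
Let $P_x$ be the connected subgroup with Lie algebra $\fp_x$. Since $\fp_x$ is perfect, $P_x$ is closed and unimodular. It satisfies (1).

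\begin{lemma}\label{flat}
Let $E$ be a rational representation of $L$ and let $\pi:X\to\mathbb P(E)$ be equivariant. Assume that $\nu=\pi_*\mu$ satisfies $\log\nu(B(z,\epsilon))/\log\epsilon\to0$ as $\epsilon\to0$, for $\nu$-almost every $z$. Then $P_x$ fixes $\pi(x)$ for almost every $x$.
\end{lemma}

{\it Proof.} Consider the probability measures
$$\theta_x^n=\frac1n\sum_{j=n+1}^{2n}\nu\big(\,\cdot\mid B(\pi(x),e^{-j})\big).$$
Let $F\subset X$ and $\delta\in\Delta$ satisfy $(\delta x,x)\in\cS$ for all $x\in F$. We claim that $\|\delta_*\theta_x^n-\theta^n_{\delta x}\|\to0$ for almost every $x\in F$. The measures $\nu_F=\pi_*(\mu|_F)$ and $\nu_{\delta F}=\delta_*\nu_F$ are dominated by $\nu$, with positive densities at $\pi(x)$ and $\pi(\delta x)$. By Besicovitch's differentiation theorem, we may use them in place of $\nu$ in $\theta^n_x$ and $\theta^n_{\delta x}$, up to an error $o(1)$. The set $\delta B(\pi(x),e^{-j})$ lies between the balls of radii $e^{-j-C}$ and $e^{-j+C}$ around $\pi(\delta x)$, where $C$ depends on $\delta$. The sequence $-\log\nu(B(\pi(\delta x),e^{-j}))$ is non-decreasing and $o(j)$. So the ratio of the measures of these two balls tends to $1$ along a set of $j$ of density one. This proves the claim.

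Restrict $\theta^n_x$ to the complement of $\mathbb P(E^{\fh_x})$ and push it to $\mathbb P(E/E^{\fh_x})$. Any weak$^*$ limit of these fields of measures is equivariant. It must vanish, because $E/E^{\fh_x}$ is expanding by Lemma \ref{lie}(1) and (H2). Hence $\theta^n_x(\mathbb P(E^{\fh_x}))\to1$ in probability.

For each fixed $z\in\mathbb P(E)$, minimality of $\fp_x$ shows that, for almost every $x$, if $\fh_x$ annihilates $z$ then so does $\fp_x$. By Fubini's theorem and since $\theta_x^n\ll\nu$, we get $\theta^n_x(\mathbb P(E^{\fp_x}))\to1$ in probability. As the support of $\theta_x^n$ shrinks to $\pi(x)$, we conclude that $\pi(x)\in\mathbb P(E^{\fp_x})$.
\hfill$\blacksquare$

{\it Proof of (3).} After a countable invariant partition of $X$, we may assume that \eqref{chevalley} holds for a single representation $E$ and that $\sigma(x)=E^{\fh_x}$ has constant dimension. Then $\sigma$ is an equivariant map to a Grassmannian $Z$. Its tangent space $\operatorname{Hom}(E^{\fh_x},E/E^{\fh_x})$ has no non-zero $\fh_x$-fixed vector, by Lemma \ref{lie}(1). By (H2) and Theorem \ref{regularity}, $\sigma$ is Lusin smooth.

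For $a\in\fl$ and a differentiable map $f$ from an open subset of $M$ to $Z$, put
$$(a\cdot f)(y)=\tfrac d{dt}\big|_{t=0}\,e^{ta}f(e^{-ta}y)\in T_{f(y)}Z.$$
Let $\fk_x^j$ be the space of $a$ for which $a\cdot\sigma$ has vanishing $j$-jet at $x$. This only depends on the $(j+1)$-jet of $\sigma$ at $x$. Put $\fk_x=\bigcap_j\fk_x^j$, which is an equivariant field of subspaces. The jets of $\sigma$ are equivariant maps to algebraic $L$-spaces, so they are fixed by $H_x$. Hence $\fh_x\subset\fk_x$.

Fix $k\ge1$. Almost all of $X$ is covered by countably many compact sets $K$ of the following kind. There are $j$ and a $C^{j+k+2}$ map $f$ such that, on $K$, the space $\fk_x=\fk_x^j$ has constant dimension and the jets of $\sigma$ of order $j+k+1$ are those of $f$. Let $x,y\in K$ and let $a\in\fk_x$ be a unit vector. The $(j+k)$-jet of $a\cdot f$ vanishes at $x$, so its $j$-jet at $y$ is $O(d(x,y)^k)$. The linear map sending $a$ to the $j$-jet of $a\cdot f$ at $y$ has kernel $\fk_y$. It has constant rank and is continuous in $y\in K$, so its smallest non-zero singular value is bounded below. Therefore
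$$d(\fk_x,\fk_y)=O(d(x,y)^k)\quad\text{for }x,y\in K.$$
So $\{\fk_x\mid x\in K\}$ has upper box dimension at most $(\dim M)/k$. Since $k$ is arbitrary, the Borel--Cantelli lemma shows that the law of $\fk_x$ has local dimension zero almost everywhere.

We can thus apply Lemma \ref{flat} to the Pl\"ucker coordinates of $\fk_x$, and get $[\fp_x,\fk_x]\subset\fk_x$. So $\fk_x\cap\fp_x$ is an ideal of $\fp_x$ containing $\fh_x$, and \eqref{generates} gives $\fp_x\subset\fk_x$. In particular, $\fp_x\cap\fl_x$ preserves the subspace $\sigma(x)$. It therefore normalizes the annihilator $\fh_x$ of $\sigma(x)$. Since $\fh_x\subset\fp_x\cap\fl_x$ by (H1), this proves (3).

{\it Proof of (2).} Restrict $\cS$ to a set on which $\fp_x$ has a constant value $\fp$. The cocycle then takes values in the normalizer $N$ of $\fp$. Let $Y$ be the set of pairs $(y,\fh)$, where $y\in M$ and $\fh=\fh^+$ is an ideal of $\fp\cap\fl_y$. By Lemma \ref{lie}(3), the projection $Y\to M$ is finite-to-one, so the volume lifts to a $\sigma$-finite $N$-invariant measure on $Y$. By (3), the map $x\mapsto(x,\fh_x)$ embeds our set in $Y$. Put $W_{(y,\fh)}=[\fh,\fp]$. The hypotheses of Theorem \ref{mautner} follow from \eqref{generates}, Lemma \ref{lie} and (H2), and its conclusion is (2).

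Finally, by \eqref{generates}, $P_x$ is trivial if and only if $H_x$ is amenable. An amenable ergodic relation has amenable hull \cite[Section 9.2]{Zi84}, and for discrete $\Delta$ the converse is (A2).
\hfill$\blacksquare$

\section{Proofs of Theorem \ref{B}, Corollary \ref{C} and Theorem \ref{D}}

We refer to \cite{Ma91} for the facts on algebraic and arithmetic groups used in this section. We call a subequivalence relation on a non-null subset of $X$ {\it bad} if it is non-amenable and all its ergodic components are null. Solid ergodicity means that there is no bad subequivalence relation.

\begin{proposition}\label{minimal}
Let $\cR$ be the equivalence relation of an algebraic system $(L,M,\Delta,X)$ with $\Delta$ discrete.
\begin{enumerate}
\item If a subgroup of $\Delta$ preserves a non-constant rational function and acts non-amenably on $\Delta X$, then $\cR$ is not solidly ergodic.
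\item If $\cR$ is not solidly ergodic, then there is a subgroup $\Delta_0<\Delta$ acting non-amenably on $\Delta X$, whose Zariski closure $L_0$ is Zariski connected and has perfect Lie algebra $\fl_0$. Moreover, there is a connected normal subgroup $P\lhd L_0$ without open orbits in $M$ such that $(\fp\cap\fl_x)^+\ne0$ for a non-null set of $x\in X$.
\end{enumerate}
\end{proposition}

{\it Proof.} (1) The orbit equivalence relation of the subgroup is non-amenable on some translate of $X$. Its ergodic components are null, because the level sets of the function are. Translating back gives a bad relation.

(2) Let $L_0$ be minimal among the algebraic subgroups that contain the values of the cocycle of some bad relation $\cS$. Then $\Delta_0=\Delta\cap L_0$ is Zariski dense in $L_0$ and acts non-amenably. The kernel of a cocycle from $\cS$ to a virtually abelian group is again bad, by (A1). So $L_0$ is Zariski connected and $\fl_0$ is perfect.

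Apply Theorem \ref{A} to $\cS$ and the system $(L_0,M,\Delta_0,X)$. There is a non-null set $X'$ on which $P_x$ is a fixed non-trivial group $P$. The restriction of $\cS$ to $X'$ is bad and its cocycle normalizes $P$, so $P\lhd L_0$ by minimality. By Theorem \ref{A}(2), almost no point of $X'$ has an open $P$-orbit. Having an open orbit is a Zariski open condition, so no point of $M$ does. Finally, $0\ne\fh_x\subset\fp\cap\fl_x$ on $X'$.
\hfill$\blacksquare$

The next lemma concerns the action of $G\times G$ on a simple Lie group $G$. It is close to A. Onishchik's results on factorizations \cite{On62}. We give a proof that uses no classification.

\begin{lemma}\label{riccati}
Let $\fl_0\subset\fg\oplus\fg$ be a semisimple subalgebra that has an open orbit in $G$. Let $\fp$ be an ideal of $\fl_0$ such that $\fp\cap\fl_x\ne0$ for a non-null set of $x$. Then $\fp$ has an open orbit.
\end{lemma}

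{\it Proof.} Let $K$ be a maximal compact subgroup of the complexification $G_{\mathbb C}$, with a bi-invariant metric. After a conjugation in $G_{\mathbb C}\times G_{\mathbb C}$, the complexifications of $\fp\subset\fl_0$ are those of the Lie algebras of compact connected groups $P_c\lhd L_c<K\times K$. Since $K$ is Zariski dense, it meets the open complex orbit. So $L_c$ has an open orbit in $K$ and is transitive. Hence the $P_c$-orbits are permuted transitively by isometries. It is enough to show that they are open.

Let $\mathfrak j\subset\operatorname{Lie}(K)$ be the isotropy algebra of $P_c$ at $e$. Its complexification is conjugate to that of a non-zero subalgebra of the simple real algebra $\fg$, so $\mathfrak j$ generates $\operatorname{Lie}(K)$ as an ideal. Put $V=[\mathfrak j,\operatorname{Lie}(K)]$. As in Lemma \ref{lie}(2), $V+[V,V]$ is an ideal. The image of $\mathfrak j$ in the semisimple quotient is central, hence zero. Thus $V$ generates $\operatorname{Lie}(K)$.

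Since all $P_c$-orbits have the same dimension, isotropy algebras act trivially on normal spaces. Let $\xi$ be a normal vector at $e$. The geodesic $\exp(t\xi)$ is normal to all the orbits it meets and is fixed by $\mathfrak j$. By dimension, $\mathfrak j$ is the full isotropy algebra along it. Let $V_t$ be the sum of the non-trivial irreducible $\mathfrak j$-submodules of the tangent space at $\exp(t\xi)$. This is the parallel translate of $V$, and it is tangent to the orbits. The Killing fields in $[\mathfrak j,\operatorname{Lie}(P_c)]$ give Jacobi fields that span $V_t$ for all $t$, and that vanish identically if they vanish once. So the shape operators $S_t$ of the orbits, which are symmetric and bounded, satisfy on $V_t$ the Riccati equation
$$S_t'+S_t^2-\tfrac14(\operatorname{ad}\xi)^2=0\quad\text{for all }t\in\R.$$
Taking traces and averaging over $t$, we get $\operatorname{ad}\xi=0$ on $V$. Hence $\xi$ is central, so $\xi=0$.
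\hfill$\blacksquare$

\subsection{Proof of Theorem \ref{B}}
One implication is Proposition \ref{minimal}(1). Assume that $\cR_{\Gamma\car G/\Lambda}$ is not solidly ergodic, and let $\Delta_0,L_0,P$ be as in Proposition \ref{minimal}(2). Let $L_1$ and $L_2$ be the Zariski closures of the projections of $\Delta_0$ to $\Gamma$ and $\Lambda$. The algebra $\fl_x$ is the graph of $\Ad(x^{-1})$. So $L_1$ and $L_2$ are non-amenable, and $\fp$ projects non-trivially to both factors.

{\bf Claim.} For any discrete $\Gamma$ and any lattice $\Lambda$, neither $L_1$ nor $L_2$ has Lie algebra $\fg$.

{\it Proof of the Claim.} By symmetry, suppose that $L_1$ does. Then $\fl_0\cap(\fg\oplus0)$ is an ideal of $\fg\oplus0$. If it is everything, then $\fp\supset[\fp,\fg\oplus0]=\fg\oplus0$, so $P$ has an open orbit. If it is zero, then $\fl_0$ is the graph of an automorphism $\alpha$ of $\fg$. In this case $\fl_0\cap\fl_x$ is isomorphic to the fixed algebra of $\Ad(x)\alpha$, which is nilpotent for almost every $x$ \cite[Chapter VII, \S4]{Bo75}. Both cases contradict the properties of $P$.
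\hfill$\square$

Suppose first that $L_1$ and $L_2$ are reductive. Then $\fl_0$ is reductive and perfect, hence semisimple. By Lemma \ref{riccati}, $L_0$ has no open orbit. By Rosenlicht's theorem it preserves a non-constant rational function, and $\Delta_0$ is the required subgroup. This settles the case of rank one, because a non-reductive algebraic subgroup lies in a proper parabolic subgroup, which is then amenable.

Now let $G$ have higher rank, and suppose that $L_2$, say, is not reductive. By Margulis' theorem, $\Lambda$ is commensurable with the image of $\mathbf A(\Z)$, where $\mathbf A$ is an adjoint $\Q$-simple group and $\mathbf A(\R)^\circ$ is the product of $G$ and a compact group. Up to finite index, $L_2$ is the image of a connected $\Q$-subgroup of $\mathbf A$. This subgroup is not reductive, so by the Borel--Tits theorem it lies in a proper parabolic $\Q$-subgroup $\mathbf Q$. Then $\mathbf A$ is isotropic, there is no compact factor, and $\Lambda$ is not cocompact. Hence $\Gamma$ and $\Lambda$ are commensurable.

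Let $\mathbf Q^-$ be an opposite parabolic $\Q$-subgroup and put $\mathbf Z=\mathbf Q\cap\mathbf Q^-$. Since $L_2$ is non-amenable, so is $[\mathbf Z,\mathbf Z](\R)$. Let $L'<G\times G$ be given by the common kernel of the $\Q$-characters of $\mathbf Q\times\mathbf Q^-$. Then $\Delta'=L'\cap(\Gamma\times\Lambda)$ is a lattice in $L'$. Write the points of the open Bruhat cell as $uzu^-$, with $z\in\mathbf Z$ and $u,u^-$ in the two unipotent radicals. For a non-trivial $\Q$-character $\chi$ of $\mathbf Z$, the rational function $uzu^-\mapsto\chi(z)$ is $L'$-invariant. The stabilizer in $L'$ of each point of the cell contains a copy of $[\mathbf Z,\mathbf Z](\R)^\circ$. By (A3), $\Delta'$ acts non-amenably.
\hfill$\blacksquare$

\subsection{Proof of Corollary \ref{C}}
(1) If the relation is not solidly ergodic, then the projection of $\Delta_0$ to $\Lambda$ has non-amenable Zariski closure $L_2$. By the Tits alternative this projection is non-amenable, hence Zariski dense. This contradicts the Claim.

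(2) Apply the last paragraph of the preceding proof to the stabilizer $\mathbf Q$ of a rational line, and then use Proposition \ref{minimal}(1).

(3) Recall that a connected non-compact simple subgroup of $G$ is conjugate to a standard $SO(j,1)^\circ$ with $j\ge2$, and has compact centralizer. Assume that the relation is not solidly ergodic. By the Claim, the non-compact factors of the semisimple groups $L_1$ and $L_2$ are $SO(V_1)^\circ$ and $SO(V_2)^\circ$, for proper Lorentzian subspaces $V_i\subset\R^{n,1}$ of dimensions $k_i+1$. By arithmeticity and the Borel--Harish-Chandra theorem, $\Gamma\cap L_1$ and $\Lambda\cap L_2$ are lattices in $L_1$ and $L_2$. So $k_1\le k(\Gamma)$ and $k_2\le k(\Lambda)$. For a non-null set of $x$, the group $L_1\cap xL_2x^{-1}$ contains a non-compact simple subgroup, whence $\dim(V_1\cap xV_2)\ge3$. For almost every $x$ this dimension is $\max(0,k_1+k_2-n+1)$. Thus $k(\Gamma)+k(\Lambda)\ge n+2$.

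Conversely, assume this inequality. Let $V_1,V_2$ realize $k(\Gamma),k(\Lambda)$, and let $\pi_1,\pi_2$ be the orthogonal projections onto them. The product $L'$ of their stabilizers meets $\Gamma\times\Lambda$ in a lattice, and it preserves the non-constant function $\operatorname{tr}(\pi_1x\pi_2x^{-1})$. For a non-empty open set of $x$, the space $V_1\cap xV_2$ is Lorentzian of dimension at least $3$, so the stabilizer of $x$ in $L'$ is non-amenable. We conclude by (A3) and Proposition \ref{minimal}(1).
\hfill$\blacksquare$

\subsection{Proof of Theorem \ref{D}}
(1) Assume that the relation is not solidly ergodic, and apply Proposition \ref{minimal}(2) to $\Delta=\Z^n\rtimes\Gamma$. The group $L_0$ is defined over $\Q$. The set of $x\in\R^n$ for which $\fp\cap\fl_x$ contains a copy of $\mathfrak{sl}_2(\R)$ is semialgebraic and non-null, so it has interior. It therefore contains a rational point $x$ at which the dimension of the $P$-orbit is maximal. Near $x$ the $P$-orbits form a foliation of positive codimension. Hence $\fp\cap\fl_x$ fixes a non-zero covector at $x$.

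The algebra $\fl_0\cap\fl_x$ is defined over $\Q$, and taking linear parts embeds it in the Lie algebra of $\mathbf G$. It has a Levi subalgebra $\fs$ defined over $\Q$. The ideal $\fp\cap\fl_x$ contains a non-compact simple ideal $\fs_1$ of $\fs$. Then $\fs_1$ is a real factor of the Lie algebra of some $\mathbf S\in\mathcal Q$. It fixes a non-zero covector, hence a non-zero vector by complete reducibility. This contradicts the assumption.

(2) The group $\mathbf S$ also fixes a non-zero rational covector. So $\Gamma\cap\mathbf S(\Z)$ fixes a non-trivial character of $\mathbb T^n$, and its ergodic components are null. This group is a lattice in $\mathbf S(\R)$, hence non-amenable, and it acts essentially freely. Its orbit equivalence relation is therefore bad.
\hfill$\blacksquare$

\end{document}
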